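\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Wall}{Wall}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}

\begin{document}

\title{Symbolic dynamics of optimal multiplicity for non-uniformly hyperbolic diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We code the non-uniformly hyperbolic orbits of a $C^{1+\beta}$ diffeomorphism of a compact manifold by a locally compact Markov shift, so that each Pesin block is covered by finitely many cylinders and each point has at most $(s+1)(u+1)$ recurrent pre-images. Here $s$ and $u$ are the stable and unstable dimensions. The theorems of Sarig and Ben Ovadia give finitely many pre-images, with no uniform bound.

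Our bound is optimal for all $s,u\geq1$. We also show that the restriction to recurrent sequences cannot be removed, and we answer a question of Buzzi on injective codings in the negative.
\end{abstract}

\maketitle
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}
Sarig \cite{Sarig} for surfaces, and Ben Ovadia \cite{BO} in every dimension, showed that the non-uniformly hyperbolic part of a $C^{1+\beta}$ diffeomorphism is a finite-to-one factor of the recurrent part of a locally compact Markov shift. Their bound on the number of pre-images depends on the point. This paper finds the best possible bound, which depends only on the stable and unstable dimensions.

\subsection{Main results}
Throughout, $f$ is a $C^{1+\beta}$ diffeomorphism of a compact smooth manifold $M$ without boundary, of dimension $d\geq2$.

A {\em topological Markov shift} (TMS) is the set $\Sigma$ of bi-infinite paths on a countable directed graph, with the left shift $\sigma$ and the metric $\exp(-\min\{|n|:\omega_n\neq\omega'_n\})$. Vertices which lie on no such path are discarded. When all degrees are finite, $\Sigma$ is locally compact and the {\em cylinders} $[v]=\{\omega:\omega_0=v\}$ are compact. The {\em recurrent part} $\Sigma^\#$ consists of the paths which visit some vertex infinitely often in the future and some vertex infinitely often in the past. A {\em coding} is a continuous map $\pi:\Sigma\to M$ with $\pi\circ\sigma=f\circ\pi$.

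For $0\leq\epsilon<\chi$ and $K\geq1$, the {\em Pesin block} $\Lambda(\chi,\epsilon,K)$ is the compact set of points $x$ along whose orbit there is an invariant splitting $E^s\oplus E^u$, with projections $P^s,P^u$, such that
$$\|d_{f^mx}f^nP^s_{f^mx}\|,\ \|d_{f^mx}f^{-n}P^u_{f^mx}\|\leq Ke^{\epsilon|m|-\chi n}\qquad(m\in\Z,\ n\geq0).$$
The splitting is unique, and we write $s(x)$, $u(x)$ for its dimensions. An ergodic invariant probability measure is {\em $\chi$-hyperbolic} if it has no Lyapunov exponent in $[-\chi,\chi]$. Such a measure is carried by $\bigcup_K\Lambda(\chi,\epsilon,K)$ for every $\epsilon\in(0,\chi)$, see \cite{BP}.

\begin{theorem}\label{main}
Let $0<\epsilon'<\chi'<\chi$. There are $\epsilon>0$, a locally compact TMS $\Sigma$ and a H\"older continuous coding $\pi:\Sigma\to M$ with the following properties.
\begin{enumerate}
\item $\pi[\Sigma^\#]$ has full measure for every $\chi$-hyperbolic measure.
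\item Each cylinder is mapped into some block $\Lambda(\chi',\epsilon',K)$. Conversely, for each $K$ there is a finite union of cylinders $C$ with
$$\Lambda(\chi,\epsilon,K)\subset\pi[C]\quad\text{and}\quad\Sigma^\#\cap\pi^{-1}[\Lambda(\chi,\epsilon,K)]\subset C.$$
\item Every $x\in\pi[\Sigma]$ has at most
$$(s(x)+1)(u(x)+1)$$
pre-images in $\Sigma^\#$, and at most countably many in $\Sigma$.
\item The maps $\omega\mapsto E^s(\pi(\omega))$ and $\omega\mapsto E^u(\pi(\omega))$ are H\"older continuous.
\end{enumerate}
\end{theorem}

Thus $\pi|_{\Sigma^\#}$ is at most $(1+\frac d2)^2$-to-one, and at most $4$-to-one on surfaces. The next result shows that the bound is optimal.

\begin{theorem}\label{lower}
Let $f$ be a transitive Anosov diffeomorphism with stable and unstable dimensions $s$ and $u$. Let $\pi$ be a uniformly continuous coding by a locally compact TMS $\Sigma$, such that $\pi[\Sigma]$ has full measure for every ergodic measure. Then some point has at least $(s+1)(u+1)$ pre-images.
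\end{theorem}

For an Anosov diffeomorphism and small $\chi$, the manifold is a single Pesin block. Property (2) then forces $\Sigma^\#$ to be the TMS of a finite graph, and theorem \ref{lower} applies to that TMS. Hyperbolic toral automorphisms realize all pairs $s,u\geq1$, so the bound in theorem \ref{main} cannot be lowered for any such pair.

One would like the bound to hold on all of $\Sigma$. This is false, even if we give up property (2) and ask only for finite fibres.

\begin{theorem}\label{infinite}
There is a $C^\infty$ diffeomorphism of the sphere $S^2$ with the following property. If $0<\chi\leq\frac12$, and $\pi$ is a H\"older continuous coding by a locally compact TMS whose image has full measure for every $\chi$-hyperbolic measure, then some point has infinitely many pre-images.
\end{theorem}

\subsection{Applications}
We have not found the bound in the literature even in the uniformly hyperbolic case, where it reads as follows.

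\begin{cor}\label{uniform}
Let $\Omega$ be a locally maximal compact hyperbolic set of $f$, with stable and unstable dimensions $s$ and $u$. Then $\Omega$ is a H\"older factor of a subshift of finite type, by a map which is at most $(s+1)(u+1)$-to-one. The map can be chosen one-to-one over the points whose forward and backward orbits are dense in $\Omega$.
\end{cor}

\begin{cor}\label{lifts}
In theorem \ref{main}, each $\chi$-hyperbolic measure with stable and unstable dimensions $s,u$ has at least one and at most $(s+1)(u+1)$ ergodic lifts, all with the same entropy as the measure. For every $n$, $\#\mathrm{Fix}(\sigma^n)\leq(1+\frac d2)^2\,\#\mathrm{Fix}(f^n)$.
\end{cor}

\subsection{Comparison to other results in the literature}
For a Markov partition of a basic set, Bowen bounds the number of pre-images by the square of the number of rectangles \cite{Bowen}. The bound in \cite{Sarig,BO} has the form $N(v)N(w)$, where $v,w$ are the symbols which recur in the past and in the future, and no control of the function $N$ is given. Theorem \ref{main} replaces the two factors by $s+1$ and $u+1$. The image of the recurrent part was described in \cite{BO2}.

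Property (2) says that the compact parts of the shift correspond to the Pesin blocks. Buzzi, Crovisier and Sarig \cite{BCS} established a correspondence of this kind for the codings of \cite{Sarig,BO}, and used it to pass strong positive recurrence from the diffeomorphism to the shift.

Buzzi \cite{Buzzi} turned these codings into injective ones, after discarding a set which is null for all invariant measures. His shift need not be locally compact. A variant in the same paper is locally compact, and injective on the recurrent part. By theorem \ref{lower}, neither can satisfy property (2) in general. Question 4 of \cite{Buzzi} asks whether the injective coding can be made locally compact. The answer is no: starting from Bowen's coding of a transitive Anosov diffeomorphism, one would contradict theorem \ref{lower}.

Zero-dimensional extensions with multiplicity bounded by the dimension, but without the Markov property, were constructed by Kulesza \cite{Kulesza}.

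Several of our tools are borrowed. Lemma \ref{lyapunov} is a quantitative form of Pesin's Lyapunov norms and of Brin's theorem on the H\"older continuity of the splitting, see \cite{BP}. Lemma \ref{marker} is a uniform version of the tower lemmas of Bonatti and Crovisier \cite{BC} and Gutman \cite{Gutman}, and follows their induction. The integers $m^\pm$ in \S\ref{proofs} are the logarithms of Sarig's window parameters $p^s,p^u$. We do not use the codings of \cite{Sarig,BO} themselves.

\subsection{Overview of the construction}
The usual construction refines a Markov cover by the Bowen--Sinai procedure, which gives no control in terms of the dimension. We proceed differently.
\begin{enumerate}
\item \underline{Sizes of charts.} We measure hyperbolicity by a Lipschitz function on $M$. Orbits which shadow each other then have almost equal parameters, so there is no inverse problem to solve.
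\item \underline{Boxes.} We choose boxes so that successive visits of an orbit to them are far apart in time, except near finitely many periodic points.
\item \underline{Markings.} Each visit is accepted or rejected, according to an estimate of its unstable coordinate which is read from a later accepted visit. A consistent set of decisions is a {\em $u$-marking}. The thresholds for acceptance are staggered like the joints in Lebesgue's brick covering, and as a result an orbit has at most $u+1$ such markings. Symmetrically, it has at most $s+1$ $s$-markings.
\item \underline{The shift.} Orbits equipped with both markings form a Markov shift.
\end{enumerate}

\subsection{Notation}\label{notation}
\begin{enumerate}
\item We embed $M$ in $\R^D$ and use the Euclidean norm $|\cdot|$. This only changes the constants $K$ of the Pesin blocks. $\Pi_x$ is the orthogonal projection onto $T_xM$, and $A^n_x:=d_xf^n\circ\Pi_x$. We also precompose $P^s_x,P^u_x$ with $\Pi_x$, so that $P^s_x+P^u_x=\Pi_x$.
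\item We fix $H\geq2$ such that for $x,y\in M$, $n\in\Z$ and $j\in\{-1,0,1\}$,
\begin{gather*}
|f^nx-f^ny|\leq H^{|n|}|x-y|,\qquad\|A^n_x\|\leq H^{|n|},\qquad\|A^n_x-A^n_y\|\leq H^{|n|+1}|x-y|^\beta,\\
|f^jx-f^jy-A^j_y(x-y)|\leq H|x-y|^{1+\beta}.
\end{gather*}
\item We put $a:=\min\{\frac\chi{20},\frac{\chi-\chi'}8\}$, $\chi_j:=\chi-ja$, $\lambda:=e^{-a}$, and
$$R_1:=4\sqrt D,\qquad R_2:=\frac{5R_1}{1-\lambda},\qquad S_j:=5^{2D+1-j}R_2\quad(0\leq j\leq2D),\qquad R:=S_0.$$
\item Four more parameters are chosen, in this order: a large integer $N$ (in \S\ref{wallsection}, in terms of $D$ and $a$ only); a large integer $W$ (in proposition \ref{centers}); a positive $\zeta\leq\min\{\frac a{10},\frac1{10N},\epsilon'\}$; and a small $\kappa\in(0,1)$.
\item $o(1)$ is a quantity which tends to $0$ with $\kappa$, uniformly in all points and times. All statements are for $\kappa$ small enough. The letter $c$ denotes positive constants which do not depend on $W,\zeta,\kappa$.
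\end{enumerate}

\section{Local linearization: charts of Lipschitz size}

\subsection{Non-uniform hyperbolicity}
If $y\in\Lambda(\chi_j,a,K)$, then the invariance of the splitting gives
\begin{equation}\label{expansion}
|P^u_yv|\leq Ke^{-\chi_{j+1}n}|A^n_yv|,\qquad|P^s_yv|\leq Ke^{-\chi_{j+1}n}|A^{-n}_yv|\qquad(v\in\R^D,\ n\geq0).
\end{equation}
For $y\in\Lambda(\chi_8,a,K)$, let $C^s_y,C^u_y$ be the non-negative symmetric matrices with
$$|C^s_yv|^2=9\sum_{n\geq0}e^{4an}|A^n_yP^s_yv|^2,\qquad|C^u_yv|^2=9\sum_{n\geq0}e^{4an}|A^{-n}_yP^u_yv|^2.$$
The matrix $C^s_y$ has the same kernel as $P^s_y$, and
\begin{equation}\label{norms}
3|P^s_yv|\leq|C^s_yv|\leq cK|v|,\qquad|C^s_{fy}A^1_yv|\leq e^{-2a}|C^s_yv|.
\end{equation}
The same holds for $C^u_y$, with $f^{-1}$ in place of $f$.

\begin{lemma}\label{lyapunov}
There is $\gamma\in(0,\beta]$ such that for all $K$ and all $y,z\in\Lambda(\chi_8,a,K)$, the norms of $P^s_y-P^s_z$, $P^u_y-P^u_z$, $C^s_y-C^s_z$ and $C^u_y-C^u_z$ are at most $cK^2|y-z|^\gamma$.
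\end{lemma}
\begin{proof}
By \eqref{expansion}, for every $n\geq0$,
$$\|P^u_yP^s_z\|\leq K\|A^n_yP^s_z\|\leq K^2(e^{-an}+H^{n+1}|y-z|^\beta).$$
Optimizing in $n$ gives a bound $cK^2|y-z|^{\gamma_1}$ with $0<\gamma_1\leq\beta$. The same bound holds for $P^s_yP^u_z$. Since $P^s_y\Pi_z-\Pi_yP^s_z=P^s_yP^u_z-P^u_yP^s_z$, it holds for $P^s_y-P^s_z$.

Hence the $n$-th terms of the series for $(C^s_y)^2$ and $(C^s_z)^2$ differ by at most $cK^3\min\{c^n|y-z|^{\gamma_1},e^{-an}\}$. The sum of these bounds is at most $cK^3|y-z|^{\gamma_2}$ with $\gamma_2>0$. Now use $\|S^{1/2}-T^{1/2}\|\leq\|S-T\|^{1/2}$ for non-negative matrices. The unstable case is symmetric.
\end{proof}

For $b\geq1$ define
$$\rho(x):=\sup_{K\geq2}\max\big\{0,\ K^{-b}-\dist(x,\Lambda(\chi_5,a,K))\big\}.$$
This function is $1$-Lipschitz, it is at most $2^{-b}$, and it is at least $K^{-b}$ on $\Lambda(\chi_5,a,K)$. The next lemma says that $\rho$ detects hyperbolicity.

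\begin{lemma}\label{gauge}
The following holds for all large $b$. If $0\leq\epsilon\leq a$ and $\rho(f^mx)\geq(Ke^{\epsilon|m|})^{-b}$ for all $m\in\Z$, then $x\in\Lambda(\chi_8,\epsilon,9K)$.
\end{lemma}
\begin{proof}
Write $x_m=f^mx$. There are $K_m\in[2,2Ke^{\epsilon|m|}]$ and $y_m\in\Lambda(\chi_5,a,K_m)$ with $|x_m-y_m|<K_m^{-b}$. Let $T_m:=\lceil a^{-1}\log(8K_m)\rceil$. Since $T_m\leq c\log K_m$, for large $b$ we have
\begin{equation}\label{closeproducts}
\|A^n_{x_m}-A^n_{y_m}\|\leq K_m^{-1}e^{-\chi T_m}\leq\tfrac18\qquad(|n|\leq T_m).
\end{equation}
Consider the operator $(\mathcal Lv)_n=v_n-A^1_{x_{n-1}}v_{n-1}$ on sequences $v_n\in T_{x_n}M$.

\medskip
\textit{Part 1: a right inverse.} Define $G_0(n,m):T_{x_m}M\to T_{x_n}M$ by
$$G_0(n,m):=\begin{cases}A^{n-m}_{x_m}P^s_{y_m}&m\leq n<m+T_m,\\-A^{n-m}_{x_m}(I-P^s_{y_m})&m-T_m\leq n<m,\\0&\text{otherwise.}\end{cases}$$
By \eqref{closeproducts}, $\|G_0(n,m)\|\leq2K_me^{-\chi_5|n-m|}$. As infinite matrices, $\mathcal LG_0=I-E$. Here $E(n,m)$ vanishes unless $n=m\pm T_m$, and has norm at most $2K_me^{-\chi_5T_m}$. Therefore
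$$\sup_m\sum_ne^{\chi_7|n-m|}\|E(n,m)\|\leq\tfrac12.$$
This norm on matrices is submultiplicative, so $J:=\sum_{j\geq0}E^j$ has norm at most $2$. The matrix $G:=G_0J$ satisfies $\mathcal LG=I$, and
\begin{equation}\label{green}
\|G(n,m)\|\leq\sum_k4Ke^{\epsilon|k|-\chi_5|n-k|}\|J(k,m)\|\leq8Ke^{\epsilon|m|-\chi_8|n-m|}.
\end{equation}

\textit{Part 2: no bounded solutions.} Let $\mathcal Lv=0$ and $V:=\sup_n|v_n|<\infty$. By \eqref{expansion} and \eqref{closeproducts},
$$|v_m|\leq|\Pi_{y_m}v_m|+\tfrac18V\leq\tfrac18\big(|A^{T_m}_{y_m}v_m|+|A^{-T_m}_{y_m}v_m|\big)+\tfrac18V\leq\tfrac58V.$$
Hence $v=0$.

\medskip
Let $E^s$, $E^u$ be the spaces of vectors with bounded forward, respectively backward, orbit. By part 2 they intersect trivially. By part 1, the identity $v=G(m,m)v-A^1_{x_{m-1}}G(m-1,m)v$ splits each $v\in T_{x_m}M$ along them. So $A^n_{x_m}P^s_{x_m}=G(m+n,m)$ for $n\geq0$, and $A^{-n}_{x_m}P^u_{x_m}=-G(m-n,m)$ for $n\geq1$. Since $\|P^u\|\leq1+\|P^s\|$, the lemma follows from \eqref{green}.
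\end{proof}

We fix such a $b$, with $b\gamma\geq3$.

\subsection{Markers}
We shall twice put sets in general position with the following form of the Lov\'asz local lemma \cite{EL}. The countable case follows from the finite one by compactness.

\begin{lemma}\label{LLL}
Take countably many independent variables, uniform on $[1,2]$, and countably many open events. Suppose that each event is determined by at most $k$ of the variables, that each variable is involved in at most $k'$ events, and that each event has probability at most $1/(4kk')$. Then some outcome avoids all the events.
\end{lemma}

Let $L:=3N(d+2)$ and
$$\delta(x):=\frac1{2H^L}\min_{1\leq j\leq L}|f^jx-x|.$$
The function $\delta$ is $1$-Lipschitz, and $\delta\circ f^{\pm1}\leq H\delta$. On the invariant set $Y:=\{\delta>0\}$ put
$$d_*(x,y):=\log\Big(1+\frac{|x-y|}{\min\{\delta(x),\delta(y)\}}\Big).$$
This is a metric, because $\delta(y)\leq\delta(x)+|x-y|$ implies
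$$\Big(1+\frac{|x-y|}{\delta(x)}\Big)\Big(1+\frac{|y-z|}{\delta(y)}\Big)\geq1+\frac{|x-z|}{\delta(x)}.$$
The maps $f^{\pm1}$ are $H^2$-Lipschitz for $d_*$, and $d_*(x,f^jx)\geq1$ for $1\leq|j|\leq L$. On the unit ball around $x$, the metric $d_*$ is uniformly equivalent to $|\cdot|/\delta(x)$. So a $d_*$-ball of radius $h\leq1$ is covered by $c(h/h')^d$ balls of radius $h'\leq h$.

\begin{lemma}\label{marker}
There are $F\subset Y$ and $\theta\in(0,1)$ such that
\begin{enumerate}
\item for each $x\in Y$, the segment $x,fx,\dots,f^Lx$ meets $F$;
\item $d_*(f^jx,x')\geq\theta$ for all $x,x'\in F$ and $1\leq j\leq N$.
\end{enumerate}
\end{lemma}
\begin{proof}
Distances and balls refer to $d_*$. Call a set {\em sparse} if it satisfies (2) for some $\theta>0$.

Let $h_0:=H^{-2L}/10$, and take a maximal $h_0$-separated subset of $Y$. Join two of its points $z,z'$ if $f^j[B(z,2h_0)]$ meets $B(z',2h_0)$ for some $1\leq|j|\leq L$. This graph has bounded degree and no loops, so it has a finite proper colouring. Let $V_i$ be the union of the $h_0$-balls around the points of colour $i$. These finitely many sets cover $Y$, and
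\begin{equation}\label{colours}
d_*(f^j[V_i],V_i)\geq h_0\qquad(1\leq|j|\leq L).
\end{equation}
It suffices to enlarge any sparse set $F$ to a sparse set which meets the segment of every point of a given $V_i$.

\medskip
\textit{Step 1: general position.} Choose $h\leq h_0$ so that the $2h$-neighbourhood of $F$ is sparse. Let $\{z_l\}$ be a maximal $h$-separated subset of $F$, and put $F':=\bigcup_lB(z_l,\vartheta_lh)$ with $\vartheta_l\in[1,2]$. Then $F'$ is sparse and contains $F$.

Let $\eta<1$. For distinct $l_0,\dots,l_d$ and for $k_0,\dots,k_d\in[0,L]$, consider the event that some $x$ satisfies
$$|d_*(f^{k_j}x,z_{l_j})-\vartheta_{l_j}h|<\eta h\qquad(0\leq j\leq d).$$
All such $x$ lie in one ball of radius $3H^{2L}h$. Cover it by $c\eta^{-d}$ balls of radius $\eta h$. Each of them confines the $d+1$ variables to a cube of side $c\eta$, so the event has probability at most $c\eta$. Each variable is involved in at most $c$ non-empty events. For small $\eta$, lemma \ref{LLL} lets us avoid all the events.

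A segment comes within $3h$ of a given $z_l$ at most once. So a segment which misses $F'$ has at most $d$ points at distance less than $\eta h$ from $F'$.

\medskip
\textit{Step 2: new points.} Suppose that the segment of $x\in V_i$ misses $F'$. Among the disjoint time intervals $[3Nk-N,3Nk+N]$, $1\leq k\leq d+1$, there is one during which $x$ stays $\eta h$ away from $F'$. Add the corresponding point $f^{3Nk}x$ to $F'$, and do this for all such $x$.

The resulting set is sparse. For an old point and a new one, this follows from the choice of $k$. For two new points it follows from \eqref{colours}, since $1\leq|j+3N(k-k')|\leq L$ when $1\leq j\leq N$.
\end{proof}

Orbits of short period cannot be marked in this way. Let $\cP$ be the set of periodic points of period at most $L$ whose Lyapunov exponents all have modulus at least $\chi_4$. It is closed and discrete, hence finite, and $\rho>0$ on it. Since these orbits are hyperbolic, there is $c_0>0$ such that
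\begin{align}
\dist(x,\cP)\leq2c_0\ &\Longrightarrow\ \dist(x,\cP)\leq c\,\delta(x),\label{periodic1}\\
\dist(f^kx,\cP)\leq h\leq2c_0\text{ for }|k|\leq n\ &\Longrightarrow\ \dist(x,\cP)\leq ce^{-an}h.\label{periodic2}
\end{align}
Define
$$\rho_1:=\min\big\{\rho,\ \max\{\delta,\ 2c_0-\dist(\cdot,\cP)\}\big\}.$$
This function is $1$-Lipschitz, takes values in $[0,1]$, and is positive on $\cP$.

\begin{lemma}\label{polynomial}
There is $b_1\geq1$ such that $\rho_1\geq K^{-b_1}$ on $\Lambda(\chi,a,K)$, for all $K\geq2$.
\end{lemma}
\begin{proof}
We know that $\rho\geq K^{-b}$ on this block. If the lemma fails, then for all large $i$ there are $K_i\geq2$ and $x_i\in\Lambda(\chi,a,K_i)$ with $\delta(x_i)<K_i^{-i}$ and $\dist(x_i,\cP)\geq c_0$. Along a subsequence, $x_i\to p$ and the minimum in $\delta(x_i)$ is attained at a fixed $j$. Then $f^jp=p$ and $p\notin\cP$. So for large $i$, the matrix $Q:=A^j_{x_i}$ has an eigenvalue $\mu$ with $e^{-\chi_4j}<|\mu|<e^{\chi_4j}$. Let $v\in\mathbb C^D$ be a unit eigenvector.

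Put $x:=x_i$, $n:=\lceil a^{-1}\log(8K_i)\rceil$ and $T:=nj$. For $l\geq1$ we have $|f^{lj}x-x|\leq c^l\delta(x)$, whence $\|A^{lj}_x-Q^l\|\leq c^l\delta(x)^\beta$. As $n\leq c\log K_i$, for large $i$ this gives $|A^T_xv|\geq\frac12|\mu|^n$ and $|A^{2T}_xv|\leq\frac32|\mu|^{2n}$. But
$$A^T_xv=A^T_xP^s_xv+A^{-T}_{f^{2T}x}P^u_{f^{2T}x}A^{2T}_xv,$$
so $\frac12|\mu|^n\leq K_ie^{-\chi_2T}(1+\frac32|\mu|^{2n})\leq\frac52K_ie^{-2aT}|\mu|^n\leq\frac5{16}|\mu|^n$, a contradiction.
\end{proof}

\subsection{Pesin charts}
We assume $W\geq L$, and define
$$r(x):=\kappa\min_{|k|\leq W}\rho_1(f^kx),\qquad q(x):=\inf_{k\in\Z}e^{5\zeta|k|}r(f^kx),\qquad X:=\{q>0\}.$$
Then $q\leq r\leq\kappa$ and $q\circ f^{\pm1}\leq e^{5\zeta}q$. Boxes will be used only at times from which $r$ decreases slowly in both directions. For $1\leq j\leq5$, let
$$\cD_j^\pm:=\{x:\ r(f^{\pm k}x)\geq e^{-j\zeta k}r(x)>0\text{ for all }k\geq0\},\qquad\cD_j:=\cD_j^+\cap\cD_j^-.$$
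On $\cD_5$ we have $q=r$. Also $\cP\subset\cD_1$, since $r$ is constant along each orbit in $\cP$.

By lemma \ref{gauge}, each $y\in X$ lies in $\Lambda(\chi_8,a,K_y)$, where $K_y:=9(\kappa/q(y))^{1/b}$. Since $b\gamma\geq3$,
\begin{equation}\label{small}
K_y^3\,q(y)^\gamma\leq9^3\kappa^\gamma=o(1).
\end{equation}

\begin{definition}
For $y\in X$ and $x\in M$, let $\xi_y(x):=(\xi^s_y(x),\xi^u_y(x))$, where
$$\xi^s_y(x):=\frac{C^s_y(x-y)}{q(y)},\qquad\xi^u_y(x):=\frac{C^u_y(x-y)}{q(y)}.$$
Put $\|x\|_y:=\max\{|\xi^s_y(x)|,\ |\xi^u_y(x)|,\ |x-y|/q(y)\}$ and $R':=10H^NR$.
\end{definition}

\begin{lemma}\label{charts}
Let $y\in X$ and $|x-y|\leq R'q(y)$.
\begin{enumerate}
\item $\|x\|_y=\max\{|\xi^s_y(x)|,|\xi^u_y(x)|\}$.
\item $|\xi^s_{fy}(fx)|\leq\lambda^{3/2}|\xi^s_y(x)|+o(1)|x-y|/q(y)$. The same holds with $\xi^u$ and $f^{-1}$.
\item $r(x)=(1+o(1))r(y)$.
\item If $z\in X$, $|z-y|\leq R'q(y)$ and $\frac12\leq q(z)/q(y)\leq2$, then $u(z)=u(y)$ and
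$$\xi_y(x)-\xi_y(z)=\frac{q(z)}{q(y)}\,\xi_z(x)+o(1).$$
\end{enumerate}
\end{lemma}
\begin{proof}
Let $w:=x-y$. By \eqref{norms}, $|\Pi_yw|\leq\frac23\max\{|C^s_yw|,|C^u_yw|\}$, while $|w-\Pi_yw|=o(1)|w|$. This gives (1). Part (2) follows from \eqref{norms}, \eqref{small}, the inequality $5\zeta\leq a/2$ and the bound $|fx-fy-A^1_yw|\leq H|w|^{1+\beta}$. Part (3) holds because $r$ is $\kappa H^W$-Lipschitz. In (4), lemma \ref{lyapunov} and \eqref{small} show that the projections and the matrices $C^s,C^u$ at $y$ and at $z$ differ by $o(1)$.
\end{proof}

\noindent\textbf{Remark}: If $y,z\in\cD_5$ and $|z-y|\leq R'q(y)$, then $q(z)/q(y)=1+o(1)$ by (3). So charts at nearby points of $\cD_5$ differ by a translation, up to $o(1)$. In particular, for base points in $\cD_5$ and values up to $5R$, the quantities $\|x\|_y$, $|\xi^s_y(x)|$ and $|\xi^u_y(x)|$ are symmetric and satisfy the triangle inequality, up to $o(1)$. We use this without further mention.

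\begin{lemma}\label{orbits}
Let $y\in X$, and suppose that $|f^kx-f^ky|\leq R'q(f^ky)$ for $0\leq k\leq n$. Write $m_k:=\|f^kx\|_{f^ky}$. Then, for $0\leq k,l\leq n$:
\begin{enumerate}
\item $|\xi^s_{f^ny}(f^nx)|\leq\lambda^n|\xi^s_y(x)|+o(1)$ and $|\xi^u_y(x)|\leq\lambda^n|\xi^u_{f^ny}(f^nx)|+o(1)$.
\item $m_k\leq\max\{\lambda^km_0,\lambda^{n-k}m_n\}$.
\item If $r(f^ky)\geq e^{-j\zeta|k-l|}r(f^ly)$, then $r(f^kx)\geq e^{-(j+1)\zeta|k-l|}r(f^lx)$.
\item If $x,y,f^nx,f^ny\in\cD_5$, then $q(f^kx)=(1+o(1))q(f^ky)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Iterating lemma \ref{charts}(2) gives (1). The same lemma gives $m_k\leq\lambda\max\{m_{k-1},m_{k+1}\}$ for $0<k<n$. If $0<m_k\leq\lambda m_{k+1}$, this forces $m_i\leq\lambda m_{i+1}$ for all $k\leq i<n$. The other case is symmetric, and (2) follows. Part (3) follows from lemma \ref{charts}(3). So does (4), because under its hypothesis the infima defining $q(f^kx)$ and $q(f^ky)$ are attained at times between $0$ and $n$.
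\end{proof}

Inequalities such as those in (3) can be multiplied along consecutive time intervals. We call (3), together with this remark, the {\em rate rule}.

\subsection{Coarse graining}
Let $R^*:=5H^{2N}R/\theta$ and $F^*:=\{x\in F\cap\cD_1:\delta(x)\geq R^*r(x)\}$. Choose a maximal set $\cA_1\subset F^*$ such that $\|g'\|_g\geq\frac14$ for all distinct $g,g'\in\cA_1$.

\begin{definition}
The points of $\cA:=\cA_1\cup\cP$ are the {\em centers}. The {\em box} and the {\em inner box} of $g\in\cA$ are
$$U(g):=\{x\in\cD_5:\|x\|_g\leq R\},\qquad I(g):=\{x\in\cD_3:\|x\|_g\leq R_2\}.$$
The {\em core} of $g$ is $\{x\in\cD_1:\|x\|_g\leq\frac13\}$. An integer $t$ is a {\em core time} of $x$ if $f^tx$ lies in some core.
\end{definition}

By maximality, the cores cover $F^*$. The points to be coded are those of $X_\infty:=\bigcup_{m\geq0}X_m\subset X$, where
$$X_m:=\{x:\ r(f^kx)\geq e^{-\zeta_1(m+|k|)}\text{ for all }k\in\Z\},\qquad\zeta_1:=\frac\zeta{4(2W+1)}.$$

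\begin{prop}\label{centers}
The following holds if $W$ is large enough.
\begin{enumerate}
\item For each $h>0$, only finitely many centers have $r(g)\geq h$. For $y\in\cD_5$, at most $N_0$ centers have $\|g\|_y\leq3R$, where $N_0$ depends only on $D$ and $R$.
\item Let $x\in U(g)$ and $f^nx\in U(g')$. If $1\leq n\leq N$, then $g\in\cP$ and $g'=f^ng$. If $n=0$ and $g\in\cP$, then $g'=g$.
\item If $x\in X_m$ and $t\in\Z$, then $x$ has a core time within $\frac13(m+|t|)+W$ of $t$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) On $\{r\geq h\}\cap\cA_1$ the numbers $K_g$ are bounded, so these centers are uniformly separated in $M$. For the second claim, $\xi_y$ maps the relevant points of $\cA_1$ to a $\frac15$-separated subset of a ball of radius $6R$ in $\R^{2D}$. At most one point of $\cP$ is relevant.

(2) Let $0\leq n\leq N$. Since $5\zeta N\leq\frac12$, the ratio $r(g')/r(g)$ lies in $[\frac12,2]$. Hence
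$$|f^ng-g'|\leq4H^NR\min\{r(g),r(g')\}.$$
Suppose that one of the two centers is in $\cP$. Then the other has $\delta\leq4H^{2N}Rr<R^*r$, so it is in $\cP$ too. As $\cP$ is finite and $\kappa$ is small, $g'=f^ng$. Suppose instead that both are in $\cA_1$. Then $d_*(f^ng,g')\leq4H^{2N}R/R^*<\theta$, so $n=0$ by lemma \ref{marker}.

(3) The function $k\mapsto e^{4\zeta_1|k-t|}\rho_1(f^kx)$ attains its minimum at some $t_0$. Since $r\leq\rho_1\leq1$, we have $4|t_0-t|\leq m+|t_0|$, so $|t_0-t|\leq\frac13(m+|t|)$. Put $z:=f^{t_0}x$ and $h:=\kappa\rho_1(z)$. By minimality, $\rho_1(f^kz)\geq e^{-4\zeta_1|k|}\rho_1(z)$ for all $k$. So for $|l|\leq W$ and $k\neq0$,
$$r(f^lz)\leq h,\qquad r(f^{l+k}z)\geq e^{-4\zeta_1(|k|+2W)}h\geq e^{-\zeta|k|}h.$$
Thus $f^lz\in\cD_1$ for $|l|\leq W$. We show that one of these points lies in a core.

Suppose that $\delta(f^kz)\geq H^LR^*h$ for some $|k|\leq W-L$. Then $f^lz\in F$ for some $l\in[k,k+L]$, and $\delta(f^lz)\geq R^*h$. So $f^lz\in F^*$, and we are done.

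Otherwise $\delta(f^kz)<H^LR^*\kappa\rho_1(z)<\rho_1(f^kz)$ for all $|k|\leq W-L$. By the definition of $\rho_1$, these points lie within $2c_0$ of $\cP$. By \eqref{periodic1} and \eqref{periodic2}, some $p\in\cP$ has $|z-p|\leq ce^{-aW}\kappa$. Now $q(p)\geq\kappa\min_\cP\rho_1$, and neither $\rho_1$ nor $C^s_p,C^u_p$ depends on $W$ or $\kappa$. So $\|z\|_p\leq ce^{-aW}$. We fix $W$ so that this is at most $\frac13$.
\end{proof}

In particular, the core times of a point of $X_\infty$ are unbounded above and below. We fix an enumeration of $\cA$.

\section{Branches and the shadowing lemma}

Let $g,g'\in\cA$ and $n\geq1$. For $x,y\in U(g)\cap f^{-n}[U(g')]$, write $x\approx y$ if $|f^kx-f^ky|\leq R'q(f^ky)$ for $0\leq k\leq n$. By lemma \ref{orbits}, this implies the stronger statements
\begin{equation}\label{tight}
\|f^kx\|_{f^ky}\leq3R,\qquad q(f^kx)=(1+o(1))q(f^ky)\qquad(0\leq k\leq n).
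\end{equation}
So $\approx$ is an equivalence relation. It has finitely many classes, since points which are close enough in $M$, in terms of $g$ and $n$, are equivalent.

\begin{definition}
The classes of $\approx$ are the {\em branches} of length $n$ from $g$ to $g'$. A branch is {\em short} if $n\leq N$, and {\em long} otherwise. It is {\em admissible} if it contains a point $y$ with $f^ny\in I(g')$.
\end{definition}

By proposition \ref{centers}(2), a short branch goes from some $g\in\cP$ to $f^ng$. It contains $g$, because $H^NR\leq R'$. In each branch $e$ we fix a {\em representative} $y_e$. We take $y_e\in\cD_1$ whenever $e$ meets $\cD_1$, and $y_e=g$ when $e$ is short.

\begin{prop}[Shadowing]\label{shadow}
Let $(t_i)_{i\in\Z}$ be strictly increasing integers, and let $e_i$ be a branch of length $n_i=t_{i+1}-t_i$ from $g_i$ to $g_{i+1}$. Suppose that each $e_i$ contains a point $y_i$ with
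$$y_i,\ f^{n_i}y_i\in\cD_2,\qquad\|y_i\|_{g_i}\leq R_1,\qquad\|f^{n_i}y_i\|_{g_{i+1}}\leq R_1.$$
Then there is a unique $x$ with $f^{t_i}x\in e_i$ for all $i$, and it satisfies $f^{t_i}x\in I(g_i)$. If two such sequences have the same branches, at the same times, over an interval containing $[-n,n]$, then their points $x,x'$ satisfy $\|x'\|_x\leq3R\lambda^n$.
\end{prop}
\begin{proof}
The last claim, and hence uniqueness, follows from \eqref{tight} and lemma \ref{orbits}(2).

For existence, put $z_k:=f^{k-t_i}y_i$ for $t_i\leq k<t_{i+1}$. Let $R_0:=3R_1/(1-\lambda)$ and $Q_k:=\{x:\|x\|_{z_k}\leq R_0\}$. Near $z_k$ the manifold is a graph over its tangent space. So by lemma \ref{charts}(1), $\xi_{z_k}$ maps $Q_k$ homeomorphically onto the product of the closed $R_0$-balls in the images of $C^s_{z_k}$ and $C^u_{z_k}$.

Either $fz_{k-1}=z_k$, or these two points lie in $\cD_2$ and $\|fz_{k-1}\|_{z_k}\leq2R_1+o(1)$. So lemma \ref{charts} gives
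$$|\xi^s_{z_k}(fx)|\leq\lambda R_0+2R_1+1\leq R_0\qquad(x\in Q_{k-1}),$$
and similarly $|\xi^u_{z_k}(f^{-1}x)|\leq R_0$ for $x\in Q_{k+1}$. We can therefore define a continuous map $(x_k)\mapsto(x'_k)$ of $\prod_kQ_k$ to itself by
$$\xi^s_{z_k}(x'_k)=\xi^s_{z_k}(fx_{k-1}),\qquad\xi^u_{z_k}(x'_k)=\xi^u_{z_k}(f^{-1}x_{k+1}).$$
By the Schauder--Tychonoff theorem it has a fixed point $(x_k)$.

This fixed point is an orbit. Indeed, let $w:=x_{k+1}-fx_k$, $w':=f^{-1}x_{k+1}-x_k$ and $z:=fz_k$. Then $P^s_{z_{k+1}}w=0$ and $P^u_{z_k}w'=0$. The first identity, lemma \ref{lyapunov} and \eqref{small} give $|P^s_zw|=o(1)|w|$. Since $|w-A^1_{z_k}w'|\leq cq(z_k)^\beta|w|$, the second gives $|P^u_zw|=o(1)|w|$. Also $|w-\Pi_zw|=o(1)|w|$. Hence $w=0$.

Let $x:=x_0$. The rate rule, applied on each interval $[t_i,t_{i+1}]$, gives $f^{t_i}x\in\cD_3$ for all $i$. Moreover $\|f^{t_i}x\|_{g_i}\leq R_0+R_1+1\leq R_2$. So $f^{t_i}x\in I(g_i)$, and $f^{t_i}x\approx y_i$.
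\end{proof}

\section{An orbit has at most $u+1$ markings}

\subsection{Walls in general position}\label{wallsection}
Let $v_1,\dots,v_{2D}$ be the standard basis vectors of $\R^D$ and their negatives. Given $\eta>0$ and numbers $\vartheta_{g,j}\in[1,2]$, the {\em wall of type $j$} of a center $g$ is
$$\Wall(g,j):=\{x\in U(g):\ |\langle v_j,\xi^u_g(x)\rangle-\vartheta_{g,j}|<\eta\}.$$

\begin{lemma}\label{walls}
There is $\eta\in(0,1)$, depending only on $D$ and $R$, for which the $\vartheta_{g,j}$ can be chosen so that each $x\in X$ lies in at most $u(x)$ walls, and in at most one wall of each type.
\end{lemma}
\begin{proof}
In this proof the constants $c$ depend only on $D$ and $R$. On $U(g)\cap U(g')$ we have $u(\cdot)=u(g)$ and
\begin{equation}\label{parallel}
\xi^u_{g'}(\cdot)=\xi^u_g(\cdot)-\xi^u_g(g')+o(1).
\end{equation}
We take $\kappa$ so small that this error is less than $\eta$, and consider two kinds of events.

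The first is that $\Wall(g,j)$ meets $\Wall(g',j)$, where $g\neq g'$. By \eqref{parallel}, this confines $\vartheta_{g,j}-\vartheta_{g',j}$ to an interval of length $6\eta$.

The second is that $u+1$ given walls have a common point, where one of the walls belongs to $g$ and $u=u(g)$. On $U(g)$, the map $\xi^u_g$ takes values in a $u$-dimensional ball of radius $R$. Cover that ball by $c\eta^{-u}$ balls of radius $\eta$. By \eqref{parallel}, each of them confines the $u+1$ variables to a cube of side $c\eta$.

All these events are open and have probability at most $c\eta$. By proposition \ref{centers}(1), each variable is involved in at most $c$ non-empty events. Now apply lemma \ref{LLL}.
\end{proof}

Put $\nu_0:=2^{2DN_0}$. The numbers $\eta$ and $\nu_0$ depend only on $D$ and $a$, and we take $N\geq1$ to be any integer with $2R\lambda^N<\eta/(8\nu_0)$. Let $x$ lie in a long branch $e$ of length $n$ from $g$ to $g'$. By lemma \ref{orbits}(1),
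\begin{gather}
|\xi^u_g(x)-\xi^u_g(y_e)|<\frac\eta{4\nu_0},\label{accuracy}\\
|\xi^s_{g'}(f^nx)|\leq R_2+1\quad\text{if $e$ is admissible.}\label{landing}
\end{gather}

\subsection{Markings}
A {\em visit} of $x\in M$ is a pair $(g,t)\in\cA\times\Z$ with $f^tx\in U(g)$. There are finitely many visits at each time. Two visits $(g,t)$, $(g',t')$ with $t<t'$ determine a branch from $g$ to $g'$ of length $t'-t$, namely the one which contains $f^tx$.

Let $\alpha$ be a set of visits of $x$. The following rule decides which visits at time $t$ are accepted. It uses only the part of $\alpha$ after time $t$.

\begin{enumerate}
\item[(a)] A {\em candidate} for the visit $(g,t)$ is a visit $(g',t')\in\alpha$ with $t'>t$, such that the branch between them is admissible. Take the candidate with the least $t'$, and then with the first $g'$. Its branch is the {\em selected branch} $e(g,t)$.
\item[(b)] Define bits $\tau_j(g,t)\in\{0,1\}$ for all visits at time $t$, by induction on $j=1,\dots,2D$. The {\em context} of $(g,j)$ is the set
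$$\{(g',i):\ i<j,\ \|g'\|_g\leq3S_j,\ (g',t)\text{ is a visit},\ \tau_i(g',t)=1\}.$$
For each $(g,j)$ there are at most $\nu_0$ possible contexts. We number them once and for all by distinct integers in $[1,\nu_0]$. If the context has number $\nu$, then
$$\tau_j(g,t)=1\iff\langle v_j,\xi^u_g(y_{e(g,t)})\rangle<\vartheta_{g,j}+\frac{\nu\eta}{2\nu_0}.$$
\item[(c)] The visit $(g,t)$ is {\em accepted} if all its bits equal $1$ and $y_{e(g,t)}\in\cD_1$.
\end{enumerate}

The dependence of the threshold on the context is the staggering. Without it, $u$ walls through a point could produce $2^u$ outcomes.

\begin{definition}
A {\em $u$-marking} of $x$ is a set $\alpha$ of visits such that every visit has a candidate, and $\alpha$ is exactly the set of accepted visits.
\end{definition}

We also need a version which starts at a finite time. Let $\cN(g_*):=\{g\in\cA:\|g\|_{g_*}\leq3R_2\}$. A {\em seed} for $x$ is a triple $(g_*,n,O)$ with $f^nx\in I(g_*)$ and $g_*\in O\subset\cN(g_*)$. Then $O\times\{n\}$ is a set of visits, and $(g_*,n)$ is a candidate for every earlier visit. Starting from $O\times\{n\}$, add the accepted visits at times $n-1,n-2,\dots$ in turn. We call the result the {\em truncated marking} with this seed.

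The {\em trace} of a set of visits $\alpha$ at $(g,t)$ is $\{g'\in\cN(g):(g',t)\in\alpha\}$.

\begin{lemma}\label{basic}
Let $\alpha$ be a truncated marking of $x$ with seed $(g_*,n,O)$, or a $u$-marking, in which case we put $n=\infty$. Let $t<n$.
\begin{enumerate}
\item If $(g,t)\in\alpha$, then $f^tx\in\cD_3^+$ and $|\xi^u_g(f^tx)|\leq R_2$. For a $u$-marking, $f^tx\in\cD_2^+$ and $|\xi^u_g(f^tx)|\leq R_1$.
\item If $f^tx$ lies in the core of $g$, then $(g,t)\in\alpha$.
\item Suppose $(g,t)\in\alpha$ and $f^tx\in I(g)$, and let $O'$ be the trace of $\alpha$ at $(g,t)$. Before time $t$, $\alpha$ coincides with the truncated marking with seed $(g,t,O')$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Follow the selected branches from $(g,t)$. They form a chain which is infinite, or ends at time $n$, where $f^nx\in\cD_3$. All their representatives lie in $\cD_1$. So the rate rule gives the claims about $\cD_3^+$ and $\cD_2^+$.

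Suppose that the first branch $e$ is long. All bits of $(g,t)$ equal $1$, so each coordinate of $\xi^u_g(y_e)$ has modulus less than $3$. By \eqref{accuracy}, $|\xi^u_g(f^tx)|\leq R_1$.

Suppose that it is short. Then $g\in\cP$, and $f^tx$ follows the orbit of $g$ for as long as the branches of the chain are short. If one of these short branches ends at time $t+k$, lemma \ref{orbits}(1) gives
$$|\xi^u_g(f^tx)|\leq\lambda^k|\xi^u_{f^kg}(f^{t+k}x)|+o(1).$$
If the short branches go on forever, we obtain the bound $o(1)$. If they lead to a long branch, we obtain $\lambda R_1+o(1)$. If they reach time $n$, then $f^kg=g_*$ by proposition \ref{centers}(2), and we obtain $\lambda R_2+o(1)$.

(2) The selected branch $e$ contains $f^tx\in\cD_1$, so $y_e\in\cD_1$. Also $|\xi^u_g(y_e)|<1$, by \eqref{accuracy} if $e$ is long, and because $y_e=g$ if $e$ is short. So all the bits equal $1$.

(3) The visit $(g,t)$ is a candidate for every earlier visit, so no earlier visit selects a candidate later than $t$. It remains to see that any candidate $(g',t)$ for an earlier visit has $g'\in\cN(g)$. If its branch is long, then $\|f^tx\|_{g'}\leq R_2+1$ by (1) and \eqref{landing}, so $\|g'\|_g\leq3R_2$. If its branch is short, then $g'\in\cP$, so $g'=g$.
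\end{proof}

\begin{theorem}\label{count}
Every $x\in X_\infty$ has at least one and at most $u(x)+1$ $u$-markings. If $f^tx$ lies in the core of a point of $\cP$ for arbitrarily large $t$, then it has exactly one.
\end{theorem}
\begin{proof}
\textit{Existence.} Take truncated markings with seeds $(g_i,n_i,\{g_i\})$, where $n_i\to\infty$ and $f^{n_i}x$ lies in the core of $g_i$. Pass to a subsequence which converges pointwise to a set $\alpha$. By lemma \ref{basic}(2), the rule at a time $t$ involves only the finitely many visits between $t$ and the next core time. So the rule passes to the limit, and $\alpha$ is a $u$-marking.

\medskip
\textit{Reduction to one time.} Let $z=f^tx$ lie in the core of $g_*$. By lemma \ref{basic}(2),(3), a $u$-marking is determined before time $t$ by its trace at $(g_*,t)$. Finitely many distinct markings already differ before some core time. So it suffices to show that at most $u(x)+1$ traces occur at $(g_*,t)$.

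If $g_*\in\cP$, then $\cN(g_*)=\{g_*\}$ and only one trace occurs. This also proves the last claim of the theorem. Assume that $g_*\notin\cP$. By proposition \ref{centers}(2), no visit at time $t$ has its center in $\cP$, so all the selected branches $e(g,t)$ are long. They contain $z\in\cD_1$, so their representatives lie in $\cD_1$. Hence acceptance at time $t$ depends only on the bits.

\medskip
\textit{Counting the bits.} For $0\leq j\leq2D$ let $\Gamma_j:=\{g\in\cA:\|z\|_g\leq S_j\}$. Let $B_j$ be the set of values which the vector
$$\big(\tau_i(g,t)\big)_{i\leq j,\ g\in\Gamma_j}$$
takes as $\alpha$ ranges over the $u$-markings of $x$. Then $\#B_0=1$. Since $\cN(g_*)\subset\Gamma_{2D}$, the number of traces is at most $\#B_{2D}$. We claim that
\begin{equation}\label{increment}
\#B_j\leq\begin{cases}\#B_{j-1}+1&\text{if $z$ lies in a wall of type $j$,}\\\#B_{j-1}&\text{otherwise.}\end{cases}
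\end{equation}
By lemma \ref{walls}, this gives $\#B_{2D}\leq u(x)+1$.

If $z\notin\Wall(g,j)$, then $\tau_j(g,t)$ is the same for all markings. Indeed, the threshold lies within $\eta/2$ of $\vartheta_{g,j}$, and the error in \eqref{accuracy} is less than $\eta/4$. So if $z\notin\Wall(g,j)$ for all $g\in\Gamma_j$, then the vector in $B_j$ is a function of the vector in $B_{j-1}$.

Otherwise, by lemma \ref{walls}, exactly one $g\in\Gamma_j$ has $z\in\Wall(g,j)$. Since $S_{j-1}=5S_j$,
$$\Gamma_j\subset\{g'\in\cA:\|g'\|_g\leq3S_j\}\subset\Gamma_{j-1}.$$
By the second inclusion, the context of $(g,j)$ takes at most $\#B_{j-1}$ values. By the first, this context and the bit $\tau_j(g,t)$ determine the vector in $B_j$.

The thresholds of different contexts are at least $\eta/(2\nu_0)$ apart. So at most one of them is at distance less than $\eta/(4\nu_0)$ from $\langle v_j,\xi^u_g(z)\rangle$. For every other context, \eqref{accuracy} shows that the context determines the bit. This proves \eqref{increment}.
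\end{proof}

\subsection{Nearby orbits have the same markings}
Two orbits in one branch need not have the same visits, since one of them may pass just outside a box. The next proposition shows that this does not affect the decisions made well inside the boxes. It is the source of the Markov property.

\begin{prop}\label{local}
Let $x,y\in I(g_0)\cap f^{-n}[I(g_*)]$ lie in the same branch of length $n$ from $g_0$ to $g_*$. Consider their truncated markings with a common seed $(g_*,n,O)$. Let $0\leq t<n$, and let $(g,t)$ be a visit of both points with $\|f^tx\|_g,\|f^ty\|_g\leq5R_2$. Then it is accepted for both points or for neither.
\end{prop}
\begin{proof}
By lemma \ref{orbits}(2),
\begin{equation}\label{near}
\|f^kx\|_{f^ky},\ \|f^ky\|_{f^kx}\leq2R_2+1\qquad(0\leq k\leq n).
\end{equation}
We prove the following by downward induction on $t\in[0,n)$:
\begin{center}
$(*_t)$\quad every common visit $(g,t)$ has the same selected branch for $x$ and for $y$.
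\end{center}

First note that $(*_t)$ implies the proposition at time $t$. We check by induction on $j$ that $\tau_j(g,t)$ is the same for both points whenever $(g,t)$ is a common visit with $\|f^tx\|_g,\|f^ty\|_g\leq S_j$. The context involves only centers $g'$ with $\|f^tx\|_{g'},\|f^ty\|_{g'}\leq S_{j-1}\leq R$. These give common visits, whose earlier bits agree. Since $S_{2D}=5R_2$, the claim follows. In the same way, $(*_t)$ implies equal decisions at every common visit $(g,t)$ with $g\in\cP$, because its contexts involve no other center.

Now let $(g,t)$ be a common visit, and let $(g',t')$ be a candidate for it in the marking of $y$. We show that $(g',t')$ belongs to the marking of $x$. By \eqref{near}, it then determines the same branch for both points, so it is a candidate for $x$ as well. By symmetry, this proves $(*_t)$.

If $t'=n$, then $g'\in O$ and there is nothing to show. Let $t'<n$. By lemma \ref{basic}(1), $f^{t'}y\in\cD_3^+$ and $|\xi^u_{g'}(f^{t'}y)|\leq R_2$. As $f^nx\in\cD_3$, the rate rule gives $f^{t'}x\in\cD_4^+$. The branch of $y$ from $(g,t)$ to $(g',t')$ is admissible, so two uses of the rate rule give $r(f^kx)\geq e^{-5\zeta(t'-k)}r(f^{t'}x)$ for $t\leq k\leq t'$. As $f^tx\in\cD_5$, we conclude that $f^{t'}x\in\cD_5$.

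Suppose that this branch is long. Then $\|f^{t'}y\|_{g'}\leq R_2+1$ by \eqref{landing}, and $\|f^{t'}x\|_{g'}\leq5R_2$ by \eqref{near}. So $(g',t')$ is a common visit, and by $(*_{t'})$ it is accepted for $x$.

Suppose that it is short. Then $g'=f^{t'-t}g\in\cP$. By \eqref{near}, $|\xi^u_{g'}(f^{t'}x)|\leq5R_2$. Lemma \ref{orbits}(1) along the orbit of $g$ gives $|\xi^s_{g'}(f^{t'}x)|\leq\lambda R+o(1)\leq R$. Again $(g',t')$ is a common visit, and by $(*_{t'})$ it is accepted for $x$.
\end{proof}

The boxes, inner boxes, cores and branches, and the conclusions of proposition \ref{centers}, are symmetric under reversal of time. We may therefore repeat the definitions of admissibility, representatives, walls and markings for $f^{-1}$, with $\xi^s$ in place of $\xi^u$. This defines {\em $s$-markings}, for which the symmetric statements hold. In particular, each $x\in X_\infty$ has between $1$ and $s(x)+1$ of them.

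\section{Symbolic dynamics}

Suppose that $x$ has a $u$-marking $\alpha^u$ and an $s$-marking $\alpha^s$. A time $t$ is a {\em cut} of $(x,\alpha^u,\alpha^s)$ if $(g,t)\in\alpha^u\cap\alpha^s$ for some $g$. By lemma \ref{basic}(1), in this case
\begin{equation}\label{cut}
f^tx\in\cD_2,\qquad\|f^tx\|_g\leq R_1.
\end{equation}
The {\em label} of the cut is $(g,O^u,O^s)$, where $g$ is the first such center, and $O^u,O^s$ are the traces of $\alpha^u,\alpha^s$ at $(g,t)$. By lemma \ref{basic}(2), every core time is a cut.

\begin{definition}
A {\em link} consists of the labels of two consecutive cuts of some triple $(y,\alpha^u,\alpha^s)$, together with the branch which $y$ follows between their centers. We call this triple a {\em witness} of the link.

Represent a link whose branch has length $n$ by a path of $n$ new vertices. Draw an edge from the last vertex of one link to the first vertex of another whenever the final label of the former is the initial label of the latter. Let $\widehat\Sigma$ be the TMS of this countable graph.
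\end{definition}

Thus $\omega\in\widehat\Sigma$ is a bi-infinite sequence of links with matching labels, which begin at times $\dots<t_i<t_{i+1}<\cdots$. By \eqref{cut}, proposition \ref{shadow} applies to their branches, and gives a point $\widehat\pi(\omega)$. By the same proposition, $\widehat\pi:\widehat\Sigma\to M$ is a H\"older continuous coding.

\begin{theorem}\label{symbolic}
\begin{enumerate}
\item For $x\in X_\infty$, the pre-images of $x$ under $\widehat\pi$ are exactly the sequences of links of the triples $(x,\alpha^u,\alpha^s)$. Hence
$$1\leq\#\widehat\pi^{-1}[\{x\}]\leq(s(x)+1)(u(x)+1).$$
\item For each $m$, the set $\widehat\pi^{-1}[X_m]$ is contained in finitely many cylinders.
\end{enumerate}
\end{theorem}
\begin{proof}
(1) The cuts of $(x,\alpha^u,\alpha^s)$ are unbounded in both directions, so they define a sequence of links. Its image is $x$, by the uniqueness in proposition \ref{shadow}.

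Conversely, let $\widehat\pi(\omega)=x$, and let $(g_i,O^u_i,O^s_i)$ be the label of $\omega$ at time $t_i$. Then $f^{t_i}x\in I(g_i)$. Choose a witness $y_i$ of the $i$-th link, with time shifted so that its two cuts are $t_i$ and $t_{i+1}$. Let $\alpha_i$ be the truncated marking of $x$ with seed $(g_i,t_i,O^u_i)$.

By lemma \ref{basic}(3), before time $t_{i+1}$ the $u$-marking of $y_i$ is the truncated marking with seed $(g_{i+1},t_{i+1},O^u_{i+1})$. So proposition \ref{local} compares it with $\alpha_{i+1}$ on $[t_i,t_{i+1})$. In particular, the trace of $\alpha_{i+1}$ at $(g_i,t_i)$ is $O^u_i$. By lemma \ref{basic}(3), $\alpha_{i+1}$ and $\alpha_i$ agree before time $t_i$. Hence the $\alpha_i$ converge, as $i\to\infty$, to a $u$-marking $\alpha^u$ of $x$. It agrees with $\alpha_{i+1}$ before time $t_{i+1}$, and has trace $O^u_i$ at $(g_i,t_i)$. Symmetrically, we obtain an $s$-marking $\alpha^s$ with traces $O^s_i$.

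Each $t_i$ is a cut of $(x,\alpha^u,\alpha^s)$. By \eqref{cut}, any $g$ with $(g,t_i)\in\alpha^u\cap\alpha^s$ lies in $\cN(g_i)$, and hence in $O^u_i\cap O^s_i$. The first element of that set is $g_i$. So the label at $t_i$ is $(g_i,O^u_i,O^s_i)$.

There are no other cuts. Suppose that $(g,t)\in\alpha^u\cap\alpha^s$ with $t_i<t<t_{i+1}$. By \eqref{cut}, the rate rule and \eqref{near}, we have $f^ty_i\in\cD_3$ and $\|f^ty_i\|_g\leq5R_2$. By proposition \ref{local} and its symmetric version, $t$ is a cut of the witness $y_i$. But $t_i$ and $t_{i+1}$ are consecutive cuts of this witness, a contradiction.

So $\omega$ is the sequence of links of $(x,\alpha^u,\alpha^s)$. The bounds now follow from theorem \ref{count}.

\medskip
(2) Let $x=\widehat\pi(\omega)\in X_m$. By proposition \ref{centers}(3), $x$ has core times in $[-T,-1]$ and in $[1,T]$, where $T$ depends only on $m$. By (1), links of $\omega$ begin at these times. So the link at time $0$ has length at most $2T$, and its two centers satisfy $r\geq\frac12e^{-\zeta_1(m+T)}$. This leaves finitely many centers, and hence finitely many labels and branches.
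\end{proof}

\section{Proof of the main results}\label{proofs}

\noindent\textbf{\underline{Proof of theorem \ref{main}:}}

\underline{Step 1:} Let $\epsilon:=\zeta_1/b_1$. Each block $\Lambda(\chi,\epsilon,K)$ lies in some $X_m$, and each $X_m$ lies in some block $\Lambda(\chi',\epsilon',K')$.

\underline{Proof:} We may take $K\geq2$. If $x\in\Lambda(\chi,\epsilon,K)$, then $f^kx\in\Lambda(\chi,a,Ke^{\epsilon|k|})$. By lemma \ref{polynomial}, $r(f^kx)\geq\kappa K^{-b_1}e^{-\zeta_1(|k|+W)}$, which is the first claim. The second follows from lemma \ref{gauge}, since $\rho\geq r$, $\chi_8\geq\chi'$ and $\zeta_1\leq\min\{a,\epsilon'\}$.

\medskip
\underline{Step 2:} Construction of $\Sigma$.

On the image of a cylinder of $\widehat\Sigma$, the function $r$ is constant up to a factor $1+o(1)$. So we can attach to each vertex $v$ an integer $\ell(v)\geq0$ with
$$|\ell(\omega_0)+\zeta_1^{-1}\log r(\widehat\pi(\omega))|\leq2\qquad(\omega\in\widehat\Sigma).$$
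Let $\Sigma$ be the set of sequences $(\omega_k,m^-_k,m^+_k)_{k\in\Z}$, where $\omega\in\widehat\Sigma$ and the integers $m^\pm_k$ satisfy
$$m^+_k=\max\{\ell(\omega_k),\ m^+_{k+1}-1\},\qquad m^-_k=\max\{\ell(\omega_k),\ m^-_{k-1}-1\}.$$
This is a TMS. We call such a sequence a {\em lift} of $\omega$, and we let $\pi$ map it to $\widehat\pi(\omega)$. Then $\pi$ is a H\"older continuous coding.

\medskip
\underline{Step 3:} $\Sigma$ is locally compact, and each cylinder is mapped into some $X_m$.

\underline{Proof:} Call $\max\{m^-,m^+\}$ the {\em height} of the vertex $(v,m^-,m^+)$. We have $m^+_{k+1}\leq m^+_k+1$ and $m^-_{k+1}\leq\max\{m^+_{k+1},m^-_k\}$, and the symmetric inequalities. So the height changes by at most $1$ along an edge. If the height at time $0$ is at most $m$, then $\ell(\omega_k)\leq m+|k|$ for all $k$, and $\widehat\pi(\omega)\in X_{m+2}$. By theorem \ref{symbolic}(2), only finitely many vertices have height at most $m$. Hence all degrees are finite.

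\medskip
\underline{Step 4:} Each $\omega\in\widehat\Sigma$ has at most countably many lifts. A lift in $\Sigma^\#$ must be the {\em minimal lift}, given by $m^\pm_k=\sup_{j\geq0}(\ell(\omega_{k\pm j})-j)$.

\underline{Proof:} The sequence $m^+_k-k$ is non-increasing. Let $h\in\Z\cup\{-\infty\}$ be its limit as $k\to\infty$. Iterating the recursion gives
$$m^+_k-k=\max\Big\{h,\ \sup_{j\geq k}(\ell(\omega_j)-j)\Big\}.$$
So $\omega$ and $h$ determine $(m^+_k)$. On $\Sigma^\#$, the numbers $m^+_k$ are bounded along a subsequence, so $h=-\infty$. The case of $m^-$ is symmetric.

\medskip
\underline{Step 5:} Conclusion.

By step 3, $\pi[\Sigma]\subset X_\infty$. So step 4 and theorem \ref{symbolic}(1) give (3).

Each $x\in X_m$ has a pre-image in $\widehat\Sigma$. The minimal lift of any such pre-image exists, and its height at time $0$ is at most $m+2$. Together with steps 1, 3 and 4, this gives (2).

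For a $\chi$-hyperbolic measure, almost every point returns to some $X_m$ infinitely often in the past and in the future. The minimal lifts of its pre-images then return to a finite set of vertices, so they lie in $\Sigma^\#$. This gives (1).

Finally, let two sequences agree on $[-n,n]$, and let $x,x'$ be their images. Then $|x-x'|\leq3R\lambda^nq(x)$ and $q(x')=(1+o(1))q(x)$. By lemma \ref{lyapunov} and \eqref{small}, the projections at $x$ and $x'$ differ by at most $c\lambda^{\gamma n}$. This gives (4). \qed

\medskip
\noindent\textbf{\underline{Proof of corollary \ref{uniform}:}}
Choose $\chi$ so that $\Omega\subset\Lambda(\chi,0,K)$ for some $K$. Then $\Omega\subset X_m$ for some $m$. By theorem \ref{symbolic}, $\widehat\pi^{-1}[\Omega]$ is a subshift on finitely many symbols, and it is mapped onto $\Omega$ with the stated bound. It is locally maximal in a subshift of finite type, because $\Omega$ is locally maximal. So it is itself of finite type.

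Now take $N$ larger than the period of some periodic point $p\in\Omega$, so that $p\in\cP$. The function $r$ is continuous, bounded away from $0$ on $\Omega$, and constant on the orbit of $p$. So all points of $\Omega$ close enough to $p$ lie in $\cD_1$, and hence in the core of $p$. By theorem \ref{count}, a point with dense forward and backward orbits has only one pair of markings. \qed

\medskip
\noindent\textbf{\underline{Proof of corollary \ref{lifts}:}}
Every invariant probability measure on $\Sigma$ is carried by $\Sigma^\#$. As in \cite{Sarig}, we obtain an ergodic lift by averaging over the finite fibres in $\Sigma^\#$ and taking an ergodic component. Finite-to-one extensions preserve entropy. Distinct ergodic lifts are carried by disjoint subsets of $\Sigma^\#$, each of which meets almost every fibre. This bounds their number. The last claim holds because periodic sequences lie in $\Sigma^\#$. \qed

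\medskip
The two lower bounds rest on the following lemma. We use Sigmund's theorem \cite{Sigmund}: on a basic set, the periodic measures are dense among the invariant measures, and the ergodic measures form a residual set.

Let $\Omega\subset M$ be a compact invariant set on which $f$ is topologically conjugate to a basic set. Let $\pi$ be a coding by a locally compact TMS $\Sigma$, all of whose fibres are finite. The pre-image of a periodic orbit is then a finite union of periodic orbits. Call a periodic point $p\in\Omega$ {\em deficient} if there are $z^s,z^u\in\Omega$, respectively forward and backward asymptotic to $p$, with the following property: for each periodic orbit $\mathcal O\subset\Sigma$ over the orbit of $p$, either no pre-image of $z^s$ is forward asymptotic to $\mathcal O$, or no pre-image of $z^u$ is backward asymptotic to $\mathcal O$.

\begin{lemma}\label{escape}
Let $\mathcal U$ be a non-empty open set of invariant probability measures on $\Omega$. If all periodic points whose measures lie in $\mathcal U$ are deficient, then some ergodic $\mu\in\mathcal U$ has $\mu(\pi[\Sigma])=0$.
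\end{lemma}
\begin{proof}
Let $C\subset\Sigma$ be compact and $j\geq1$. The set $\{\mu\in\mathcal U:\mu(\pi[C])<1/j\}$ is open, since $\pi[C]$ is closed. As $\Sigma$ is $\sigma$-compact, by the theorems of Baire and Sigmund it suffices to approximate the measure of each deficient point $p$ by measures $\mu_n$ with $\mu_n(\pi[C])\to0$.

Let $T_n$ be $n$ times the period of $p$. Consider the pseudo-orbit
$$z^s,\ fz^s,\ \dots,\ f^{T_n-1}z^s,\ f^{-T_n}z^u,\ \dots,\ z^u.$$
By transitivity we can close it up in $o(n)$ further steps, with jumps which tend to $0$ as $n\to\infty$. So there are periodic points $p_n\in\Omega$, fixed by $f^{2T_n+o(n)}$, which shadow these pseudo-orbits with errors tending to $0$. Their measures $\mu_n$ converge to the measure of $p$.

Let $Z$ be the finite pre-image of the orbit of $p$. Choose a compact open neighbourhood $V$ of $Z$ so small that an orbit segment in $V$ follows a single periodic orbit of $Z$, symbol by symbol. Enlarge $C$ to contain $V\cup\sigma[V]\cup\sigma^{-1}[V]$. The compact set $\pi[C\setminus V]$ misses the orbit of $p$. So there is $k_0$ such that, for large $n$,
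$$f^kp_n\notin\pi[C\setminus V]\qquad\text{for all }k\in J_n:=[k_0,2T_n-k_0].$$

Suppose that for infinitely many $n$, some $k\in J_n$ has $f^kp_n\in\pi[C]$. A pre-image of $f^kp_n$ in $C$ lies in $V$. Its two neighbours along the orbit lie in $C$, and hence in $V$ if their times are in $J_n$. Continuing in this way, we find that $p_n$ has a pre-image $\omega^n$ which stays in $V$ throughout $J_n$. Along a subsequence, these pre-images follow the same periodic orbit $\mathcal O\subset Z$, and both $\sigma^{k_0}\omega^n$ and $\sigma^{2T_n-k_0}\omega^n$ converge. The first limit lies over $f^{k_0}z^s$ and is forward asymptotic to $\mathcal O$. The second lies over $f^{-k_0}z^u$ and is backward asymptotic to $\mathcal O$. This contradicts deficiency. Therefore $\mu_n(\pi[C])\to0$.
\end{proof}

\noindent\textbf{\underline{Proof of theorem \ref{lower}:}}
We use Hurewicz's theorem \cite[Theorem 1.12.2]{Engelking}: if a continuous map from a zero-dimensional compact metric space onto a metric space is at most $k$-to-one, then the image has dimension at most $k-1$. Assume that all fibres of $\pi$ have fewer than $(s+1)(u+1)$ points.

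Let $h$ be an expansivity constant of $f$ which is smaller than the size of the local invariant manifolds. Choose $l$ so that sequences which agree on $[-l,l]$ have images within $h/2$ of each other. Let $p$ be periodic and $\pi(\omega)=p$. Let $Z^u(\omega)$ and $Z^s(\omega)$ be the sets of sequences which agree with $\omega$ on $(-\infty,l]$ and on $[-l,\infty)$, respectively. They are compact, and $\pi$ maps them into $W^u_{\rm loc}(p)$ and $W^s_{\rm loc}(p)$.

\medskip
\underline{Step 1:} One of these two images is nowhere dense in its manifold.

\underline{Proof:} Otherwise they have dimensions $u$ and $s$. By Hurewicz's theorem there are $u+1$ sequences in $Z^u(\omega)$ with a common image, and $s+1$ sequences in $Z^s(\omega)$ with a common image. Join the past of any of the latter to the future of any of the former. This gives $(s+1)(u+1)$ distinct sequences. The orbits of their images stay within $h$ of each other at all times, so the images coincide. This contradicts our assumption.

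\medskip
\underline{Step 2:} The point $p$ is deficient.

\underline{Proof:} Each periodic orbit over the orbit of $p$ contains some $\omega\in\pi^{-1}[\{p\}]$. The sequences which are backward asymptotic to it form the set $\bigcup_{k\in\Z}\sigma^k[Z^u(\omega)]$. If $\pi[Z^u(\omega)]$ is nowhere dense in $W^u(p)$, then the image of this union meets $W^u(p)$ in a meagre set. Choose $z^u\in W^u(p)$ outside the finitely many meagre sets obtained in this way. Choose $z^s\in W^s(p)$ symmetrically. By step 1, these points have the required property.

\medskip
By lemma \ref{escape}, some ergodic measure gives $\pi[\Sigma]$ measure zero. This contradicts the hypothesis. \qed

\medskip
\noindent\textbf{\underline{Proof of theorem \ref{infinite}:}}
Let $Q_0:=[0,1]\times[0,\frac13]$ and $Q_1:=[0,1]\times[\frac23,1]$. Put
$$f(x,y):=\Big(\frac x{1+2x},\,3y\Big)\ \text{ near }Q_0,\qquad f(x,y):=\Big(\frac{x+2}3,\,3y-2\Big)\ \text{ near }Q_1.$$
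This is an orientation preserving embedding of two disjoint discs, so it extends to a $C^\infty$ diffeomorphism of $S^2$. Both horizontal maps shrink a distance $t$ in $[0,1]$ to at most $t/(1+2t)$. So on $\Omega:=\bigcap_nf^n[Q_0\cup Q_1]$, the map $f$ is conjugate to the full shift on $\{0,1\}$. The origin is a fixed point with a neutral horizontal direction.

Let $\mathcal U$ be the open set of invariant measures on $\Omega$ with $\mu(Q_1)>\frac12$. An ergodic $\mu\in\mathcal U$ has one exponent equal to $\log3$, and one less than $-\frac12\log3$. So it is $\chi$-hyperbolic. Assume that all fibres of $\pi$ are finite. By lemma \ref{escape}, we reach a contradiction once we show that each periodic point $p\in\Omega$ other than the origin is deficient.

Let $z^u\in\Omega$ have the past itinerary of $p$, and only the symbol $0$ in the future. Let $z^s\in\Omega$ have the future itinerary of $p$, and only the symbol $0$ in the past. Suppose that they have pre-images $\omega^u$ and $\omega^s$ which are respectively backward and forward asymptotic to the same periodic orbit. After shifting these sequences, we may assume that $\omega^u_0=\omega^s_0$. Join the past of $\omega^s$ to the future of $\omega^u$, and let $z$ be the image of the resulting sequence. Put $z':=\pi(\omega^u)$.

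The point $z$ is backward asymptotic to the origin, and $z'$ to the orbit of $p$. So $z\neq z'$. By H\"older continuity, $|f^nz-f^nz'|$ tends to $0$ exponentially fast. Both forward orbits converge to the origin, so they eventually lie on the half-line $\{y=0,\ x\geq0\}$. There $f$ fixes the origin, and elsewhere it increases $1/x$ by $2$. Two distinct orbits on this half-line are therefore at distance at least $c/n^2$ at time $n$, a contradiction. Hence $p$ is deficient. \qed

\end{document}
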